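# Finite-time blow-up for the Serre–Green–Naghdi equations from smooth data of positive depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the one-dimensional Serre–Green–Naghdi equations, with flat bottom and no surface tension, are not globally well-posed. There are smooth, compactly supported perturbations of the rest state, with positive depth and arbitrarily small energy, for which the free surface reaches the bottom in finite time.

## 1. Introduction

The Serre–Green–Naghdi equations for the depth $h>0$ and the velocity $u$ are

$$
h_t+(hu)_x=0,\qquad u_t+uu_x+gh_x=\frac1{3h}\,\partial_x\Big(h^3\big(u_{xt}+uu_{xx}-u_x^2\big)\Big), \tag{1}
$$

with $x\in\mathbb R$ and $g>0$. They conserve the energy

$$\mathcal H=\frac12\int g(h-1)^2+hu^2+\tfrac13h^3u_x^2\,dx.$$

**Previous results.** For data with $\inf h>0$, local well-posedness is due to Li [14] and Israwi [12] in dimension one, and to Alvarez-Samaniego–Lannes [1] and Duchêne–Israwi [6] in dimension two. Whether dispersion makes these solutions global has remained open; see [13], the numerical study [7], and the introduction of the recent paper [16]. To my knowledge, the closest blow-up results are the following.

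- Bae and Granero-Belinchón [3], complementing [4], showed that certain periodic data which *already touch the bottom* have no global smooth solution. Such data lie outside the local theory.
- Blow-up is known for modified equations: a nondispersive regularization of the Saint-Venant system (Liu–Pego–Pu [15]), and (1) with surface tension (Guelmame [10, 11]).

We settle the question for (1) itself.

**Theorem.** *For every $\delta>0$ there are $T\in(0,\delta)$ and data $(h_0,u_0)$, with $h_0$ even, $u_0$ odd and*

$$h_0-1,\ u_0\in C_c^\infty(\mathbb R),\qquad \inf h_0>0,\qquad \mathcal H(h_0,u_0)<\delta,$$

*with the following property. The solution of (1) has positive depth on $[0,T)$, satisfies $(h-1,u)\in C^1([0,T);H^s)$ for all $s$, and for some $c,C>0$ and $t$ near $T$,*

$$
\frac{c\,(T-t)^2}{\log\log\frac1{T-t}}\le h(t,0)\le C\,(T-t)^2 .
$$

*In particular $\int_0^tu_x(t',0)\,dt'\to+\infty$ as $t\to T$.*

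By rescaling, this holds for the flat-bottom system of [6] with any fixed $\epsilon,\mu>0$. It also gives blow-up for the two-dimensional equations on $\mathbb R\times\mathbb T$. The data are not small in high Sobolev norms, and no stability of the singularity is claimed.

**The mechanism.** Each fluid column behaves like a ball that falls under gravity and is repelled from the bottom by the force $p/h^2$, where $p$ is the depth-integrated pressure. At the time $-2^{-n}$, a symmetric pair of thin *blocks* of columns nearly hits the bottom and spreads, pushing two heavy *walls* outwards. This creates a short pressure pulse between the blocks and leaves a lower pressure behind. The central column bounces on these pulses infinitely often and reaches the bottom at time $0$.

Each bounce is hyperbolic, with an expansion factor that tends to infinity. Later blocks and walls can therefore be launched from the bouncing core by initial perturbations smaller than any power of their width. This is why the data can be $C^\infty$.

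The principle that each scale amplifies the seed of later ones is that of the layer cascades of Córdoba, Martínez-Zoroa and their collaborators; see [5, 18]. Section 3 is in the spirit of the anti-integrable limit [2]. The proof uses no result from these works.

## 2. Mass coordinates and scales

### The equations

We use the classical column formulation [9, 17]. After constant rescalings of $t$ and $x$, (1) reads

$$D_th+hu_x=0,\qquad hD_tu+p_x=0,\qquad p=h^2(D_t^2h+2),$$

where $D_t=\partial_t+u\partial_x$. Let $m$ be the mass coordinate, $dm=h\,dx-hu\,dt$, and put $\tau=1/h$. Dots denote $\partial_t$ at fixed $m$, and primes denote $\partial_m$. Then $\dot\tau=u'$ and $\dot u=-p'$, which leads to

$$
\ddot h=\frac p{h^2}-2, \tag{2}
$$

$$
-p''+ap=S,\qquad a=\frac1{h^4},\quad S=\frac{2\dot h^2}{h^3}+\frac2{h^2}. \tag{3}
$$

Conversely, (2) and (3) imply

$$
\ddot\tau=S-ap=-p''. \tag{4}
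$$

So a smooth even solution of (2)–(3) gives a solution of (1), with $x=\int_0^m\tau$ and $u=\int_0^m\dot\tau$.

If $h,1/h,\dot h$ are bounded and $h>0$, the maximum principle shows that (3) has a unique bounded solution $P[h,\dot h]\in W^{2,\infty}$. It is positive, and it is Lipschitz in $(h,\dot h)\in L^\infty$ when these bounds are fixed. Thus (2)–(3) is an ordinary differential equation in $L^\infty$.

It is also one for $(h-1,\dot h)\in H^k$, $k\ge1$. Since $p-2$ solves (3) with source $S-2a$, Moser's inequalities give

$$\|p-2\|_{H^{k+2}}\le C\|(h-1,\dot h)\|_{H^k},$$

where $C$ depends only on $k$ and the sup norms of $h,1/h,\dot h$. Hence *all Sobolev regularity persists as long as these three sup norms stay bounded.*

### The scales

For large integers $n$, set

$$
\ell_n=2^{-n},\quad t_n=-\ell_n,\quad s_n=-\tfrac32\ell_n,\quad T_n=[s_n,s_{n+1}],
$$

$$
\varepsilon_n=1/\log n,\qquad J_n=\lfloor\log\log\log n\rfloor,\qquad \Lambda_n=2^{J_n}.
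$$

Then $\Lambda_n\to\infty$, and for every $C$ we have $\Lambda_n^C\varepsilon_n\to0$ and $\exp(\varepsilon_n^{-C})=\ell_n^{-o(1)}$. The remaining parameters are as follows, with the index $n$ omitted on the right.

| Meaning | Definition |
|---|---|
| speed of the falling block | $W_n=\Lambda\ell$ |
| its depth at impact | $d_n=\varepsilon\Lambda^{-1/2}\ell^2$ |
| duration of the impact | $\theta_n=d/W=\varepsilon\Lambda^{-3/2}\ell$ |
| impulse | $I_n=d^2W=\varepsilon^2\ell^5$ |
| position of the block | $m_n=\ell^3$ |
| mass it pushes | $M_n=m_{n-1}-m_n=7\ell^3$ |
| mass of the block | $\mu_n=d^4/M\le\ell^5$ |
| resulting wall speed | $v_n=I/M=\mu/(d\theta)$ |
| final depth of the block | $\xi_n=d\theta/\ell=\varepsilon^2\Lambda^{-2}\ell^2$ |

On $T_n$ we use the functions

$$
\rho_n(t)=\varepsilon_n\ell_n+|t-t_n|,\qquad E_n(t)=\frac{I_n\theta_n}{(\theta_n+|t-t_n|)^2}.
$$

Note that

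$$\varepsilon_n^3\Lambda_n^{-3/2}\ell_n^4\le E_n\le\varepsilon_n\Lambda_n^{3/2}\ell_n^4. \tag{5}$$

**Conventions.** We choose, in this order, large constants $Q$, $K$ and $n_0$, and put $n_1=\lfloor n_0/4\rfloor$.

- The constants $c_0,C_0$ are absolute. In particular they do not depend on $K$.
- The constants $c,C$, and those implicit in $O(\cdot)$ and $\asymp$, may depend on $K$.
- The symbol $o(1)$ denotes a quantity that tends to zero with the level index, for fixed $K$, uniformly in everything else.

All level indices are at least $n_1-1$. So every $o(1)$ is as small as we wish once $n_0$ is large.

**Lemma 1.** *Let $A\ge2$ and $\ell>0$. Consider $\ddot z=q/z^2-2$ on an interval of length at most $A\ell$, where $A^{-1}\le q/\ell^4\le A$. If initially $z\ge\ell^2/A$ and $|\dot z|\le A\ell$, then $z$ exists on the whole interval, with $z\ge A^{-C_0}\ell^2$ and $|\dot z|\le A^{C_0}\ell$.*

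*Proof.* Scale to $\ell=1$. Since $\ddot z\ge-2$, we have $\dot z\ge-3A$. While $z\le1/(2A)$, we have $\ddot z\ge1/(2Az^2)$. So on each excursion below $1/(2A)$, the function $z$ is convex, and $\dot z^2+1/(Az)$ is nonincreasing during the descent. Hence $1/(Az)\le9A^2+2$. This bounds $\ddot z$, and therefore $\dot z$. ∎

When $\ell=\ell_n$ and $A=\varepsilon_n^{-6}$, Gronwall's inequality for the linearized equation, or for a difference of two solutions, loses only the factor

$$
\exp(A^{C_0})=\ell_n^{-o(1)}. \tag{6}
$$

## 3. Bouncing trajectories

Define $\underline q_n=E_n/K$ for $|t-t_n|\le\theta_n$, and $\underline q_n=\varepsilon_n^5\ell_n^4$ elsewhere on $T_n$. Call a measurable function $q$ *admissible on $T_n$* if $\underline q_n\le q\le KE_n$ there. Then $\varepsilon_n^5\ell_n^4\le q\le\ell_n^4$, and

$$
\frac{I_n}K\le\int_{T_n}q\le2KI_n,\qquad \int_{T_n}q\,\frac{|t-t_n|}{\rho_n}=o(I_n). \tag{7}
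$$

For the last estimate, split the integral at $|t-t_n|=\sqrt{\theta_n\varepsilon_n\ell_n}$ and use $\theta_n=o(\varepsilon_n\ell_n)$.

In this section we fix $j\ge n_1$ and $b\in[-\frac35\ell_j,\ell_j]$. The function $q$ is admissible on $T_{n_1},\dots,T_j$ and is replaced by zero outside these intervals. We call the points $t_{n_1-1}<t_{n_1}<\dots<t_j<b$ *nodes*. The index $n$ ranges over $n_1,\dots,j$.

**Lemma 2.** *Let $\alpha$ and $f$ be bounded and vanish outside $[s_{n_1},s_{j+1}]$, with $\alpha\asymp q/(\ell_n\rho_n)^3$ on each $T_n$. If $\ddot\eta+\alpha\eta=f$ and $\eta(t_{n_1-1})=0$, then for every $r\ge0$,*

$$
\max_n\ \ell_n^r\sup_{T_n}\big(|\eta|+\ell_n|\dot\eta|\big)\le C(r)\Big(\max_n\ \ell_n^{r+2}\sup_{T_n}|f|+\ell_j^r|\eta(b)|\Big).
$$

*The constant $C(r)$ is independent of $j$, $b$, $q$ and $n_0$.*

*Proof.* Admissibility and (7) give

$$
\int_{T_n}\alpha\asymp\frac1{\varepsilon_n\ell_n},\qquad \int_{T_n}\alpha\,|t-t_n|=o(1). \tag{8}
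$$

Put

$$V_n=\ell_n\sup_{T_n}|\dot\eta|,\qquad U_n=V_n+|\eta(t_n)|/\varepsilon_n,\qquad F_n=\ell_n^2\sup_{T_n}|f|,$$

and set these to zero for indices out of range. Then $\sup_{T_n}|\eta|\le U_n$, so

$$\int_{T_n}|t-t_n||\ddot\eta|\le o(1)U_n+CF_n.$$

If $s$ lies between consecutive nodes $t'<t''$, Taylor's formula gives

$$
(t''-t')|\dot\eta(s)|\le|\eta(t')|+|\eta(t'')|+\int_{t'}^s(t-t')|\ddot\eta|+\int_s^{t''}(t''-t)|\ddot\eta| .
$$

Hence $\ell_n\big(|\dot\eta(s_n)|+|\dot\eta(s_{n+1})|\big)\le R_n$, where $R_n$ denotes a quantity of the form

$$
o(1)(U_{n-1}+U_n+U_{n+1})+C(F_{n-1}+F_n+F_{n+1})+C|\eta(b)|\mathbf 1_{n=j}.
$$

By (8),

$$\int_{T_n}\alpha\eta=\eta(t_n)\int_{T_n}\alpha+o(1)V_n/\ell_n.$$

Integrating the equation over $T_n$ therefore gives $|\eta(t_n)|/\varepsilon_n\le R_n$. Integrating $|\ddot\eta|\le\alpha|\eta|+|f|$ from $s_n$ then gives $V_n\le R_n$. Thus $U_n\le R_n$.

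Multiply this by the weight $\min(\ell_n,\ell_{n(r)})^r$, which is comparable to $\ell_n^r$. Consecutive weights are equal for $n<n(r)$ and have ratio $2^r$ afterwards. Choose $n(r)$ so large that $2^r\,o(1)\le1/6$ for $n\ge n(r)$. After taking the maximum over $n$, the $U$ terms on the right are absorbed. ∎

For a trajectory $z$, let $L_n(z)$ be its free-fall landing time computed at $s=s_{n+1}$. That is, $L_n(z)$ is the larger root of $z(s)+\dot z(s)(t-s)-(t-s)^2$.

**Lemma 3.** *The problem*

$$\ddot z=q/z^2-2,\qquad z(t_{n_1-1})=z(b)=0$$

*has a solution $z=z_j[q,b]$ such that*

$$
c\,\ell_n\rho_n\le z\le C\ell_n\rho_n,\qquad|\dot z|\le C\ell_n\qquad\text{on }T_n. \tag{9}
$$

*It is the only solution satisfying (9), and it depends smoothly on $(q,b)\in L^\infty\times\mathbb R$. Moreover $L_n(z)=t_{n+1}+O(\varepsilon_n\ell_n)$ for $n<j$, and*

$$
z(t)=(b-t)(t-\tilde t_j)\quad\text{for }t\ge s_{j+1},\qquad \tilde t_j=t_j+O(\varepsilon_j\ell_j). \tag{10}
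$$

*Proof.* Let $Z$ vanish at the nodes and solve $\ddot Z=-2$ between them. Then $Z\asymp\ell_n|t-t_n|$ on $T_n$. Let $\omega_n$ be the piecewise affine function equal to $1$ at $t_n$ and $0$ at the other nodes. It satisfies $\omega_n\ge3/8$ on $T_n$. We look for

$$
z=Z+\sum_n\gamma_n\omega_n-e,
$$

where the numbers $\gamma_n$ and the continuous function $e$ on $[s_{n_1},s_{j+1}]$ satisfy

$$
\frac1{2\sqrt K}\le\frac{\gamma_n}{\varepsilon_n\ell_n^2}\le2\sqrt K,\qquad 0\le e\le\frac{\varepsilon_n\ell_n^2}{100\sqrt K}\quad\text{on }T_n. \tag{11}
$$

Every such $z$ satisfies $z\asymp\ell_n\rho_n$ on $T_n$.

Given $(\gamma,e)$, let $\hat e$ vanish at the nodes and solve $-\partial_t^2\hat e=q/z^2$ between them. The Green's function is bounded by the distance from the source point to the nodes. So (7) gives $0\le\hat e\le o(\varepsilon_n\ell_n^2)$ on $T_n$.

The derivative of $\hat e$ jumps at $t_n$ by $A_n=\int\omega_nq/z^2$. On $T_n$ we have $z=\gamma_n-e+O(\ell_n|t-t_n|)$, and therefore

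$$
\Big|\frac{\omega_n}{z^2}-\frac1{(\gamma_n-e)^2}\Big|\le\frac C{\gamma_n^2}\,\frac{|t-t_n|}{\rho_n}.
$$

By (7), the intervals $T_{n\pm1}$ contribute $o(\varepsilon_n\ell_n)$ to $A_n$. Since $e\le\gamma_n/50$, it follows that

$$0.9\int_{T_n}q\le\gamma_n^2A_n\le1.1\int_{T_n}q.$$

The derivative of $Z+\sum\gamma_k\omega_k$ jumps at $t_n$ by an amount $\Delta_n\in[1.3\,\ell_n,\,3.1\,\ell_n]$. Put $\hat\gamma_n=(\gamma_n^2A_n/\Delta_n)^{1/2}$. By (7), the pair $(\hat\gamma,\hat e)$ satisfies (11).

The map $(\gamma,e)\mapsto(\hat\gamma,\hat e)$ is continuous and compact, so it has a fixed point by Schauder's theorem. There $A_n=\Delta_n$, so $z$ is $C^1$ and solves the problem.

The bound on $\dot z$ follows from $\int_{T_n}q/z^2\le C\ell_n$ and the mean value theorem. Between nodes, $z-Z$ is convex and of size $O(\varepsilon_n\ell_n^2)$, so its derivative at $s_{n+1}$ is $O(\varepsilon_n\ell_n)$. This gives the statement on $L_n$, and (10).

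The difference of two solutions satisfies Lemma 2 with $\alpha=q(z+\tilde z)/(z\tilde z)^2$ and zero data. This proves uniqueness, even with $c/2$ and $2C$ in (9). Lemma 2 also shows that $z(b)$ has nonzero derivative with respect to the initial slope. Smooth dependence follows from the implicit function theorem. ∎

## 4. The construction with finitely many impacts

Fix $N>4n_0+1$. We work on the time interval $[t_*,s_{N+1}]$, where $t_*=s_{n_0+1}$. All functions are even in $m$, and we describe them for $m\ge0$.

### Regions

The *blocks* are $B_i=[m_i-\mu_i,m_i]$ for $n_0\le i\le N$. The *gaps* are

$$
G_i=(m_{i+1},m_i-\mu_i)\quad(n_0\le i<N),\qquad G_N=[0,m_N-\mu_N),\qquad G_{n_0-1}=(m_{n_0},m_{n_0-1}].
$$

A subinterval of $G_i$ of length $\ell_i^Q$ adjacent to a block is a *layer*. The rest of the gap is a *wall*. Put

$$\mathcal C_i=G_i\cup B_i\quad(\text{with }B_{n_0-1}=\emptyset),\qquad \Omega_n=[0,m_n-\mu_n).$$

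The *exterior* is the region $m>m_{n_0-1}$. Let $\kappa=\ell_{n_0}^{3/2}$. Fix a smooth function $h_{\rm ex}$ with values in $[\kappa,1]$ that equals $1$ outside the *notch* $[\kappa,\kappa+3\kappa^2]$ and equals $\kappa$ on the middle third of the notch.

### Truncated pressure

For $t\in T_n$ with $n_0<n\le N$, we want the pressure to satisfy:

- **(P1)** $\underline q_n\le p\le KE_n$ on $[0,m_n]$;
- **(P2)** $\varepsilon_i^5\ell_i^4\le p\le\ell_i^4$ on $\mathcal C_i$, for $n_0-1\le i<n$;
- **(P3)** $0\le p\le Kh_{\rm ex}^2$ in the exterior.

Given any continuous even function $p(t,m)$, let $q$ be its pointwise truncation to these ranges. At earlier times, put $q=E_n$ on $T_n$ for $n_1\le n\le n_0$. This artificial past serves only to define the data at $t_*$.

For $m\in\mathcal C_i$, the function $q(\cdot,m)$ is admissible up to level $i$, and $q\ge\varepsilon_i^5\ell_i^4$ at all times.

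### Trajectories

For each $m$ we now select a solution of $\ddot h=q/h^2-2$.

On $\Omega_{n_0}$, choose smooth functions $\nu$ (the launch level) and $\beta$ (the scaled landing time) such that

$$
(\nu,\beta)=(\lfloor i/4\rfloor,\,1)\ \text{ on the wall of }G_i,\qquad(\nu,\beta)=(i-J_i,\,-1/\Lambda_i)\ \text{ on }B_i.
$$

On the layers, interpolate with a rescaled fixed smooth step function. On the layer adjacent to $B_{n_0}$, keep the wall values. Then on $\mathcal C_i$,

$$
\lfloor i/4\rfloor\le\nu\le i-2,\qquad|\partial_m^k(\nu,\beta)|\le C(k)\,\ell_i^{-(Q+1)k}\quad(k\ge1). \tag{12}
$$

Let $\chi:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. For $m\in\Omega_{n_0}$, put $j=\lfloor\nu(m)\rfloor$ and define

$$
\tilde z=z_{j+1}[q,\beta\ell_{j+1}],\qquad b=\big(1-\chi(\nu-j)\big)\beta\ell_j+\chi(\nu-j)L_j(\tilde z),\qquad z=z_j[q,b]. \tag{13}
$$

Let $h(\cdot,m)$ be the solution of $\ddot h=q/h^2-2$ that equals $z$ on $[s_{n_1},s_{j+1}]$. It exists up to $s_{N+1}$ by Lemma 1.

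When $\chi=1$, uniqueness in Lemma 3 shows that $h=\tilde z$ up to $s_{j+2}$. So the definition matches smoothly across integer values of $\nu$. Note that $b=t_i$ on $B_i$, while $b=\ell_j>0$ on walls.

For the remaining labels we prescribe $(h,\dot h)$ at $t_*$:

- on $B_{n_0}$ it equals $(\xi_{n_0},-\xi_{n_0}/\ell_{n_0})$;
- on the wall of $G_{n_0-1}$ it equals $(1,0)$;
- on the two layers adjacent to $B_{n_0}$ it is a smooth convex interpolation of the neighbouring data, overriding (13);
- in the exterior it equals $(h_{\rm ex},-\lambda\varphi)$, where $\varphi\in C_c^\infty(1,2)$ is fixed with $\int\varphi=1$, and $\lambda=\int_0^{m_{n_0-1}}(\dot h/h^2)(t_*)\,dm$.

The choice of $\lambda$ makes $u(t_*)=\int_0^m\dot\tau$ vanish for $m\ge2$.

**Lemma 4.** *For any $p$, the following hold for $t\in T_n$ with $t\ge t_*$ and $n_0\le n\le N$.*

**(a)** *On $B_i$, $i\le n$, we have $\ell_i^{2+o(1)}\le h\le\ell_i^{2-o(1)}$ and $|\dot h|\le\ell_i^{1-o(1)}$.*

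**(b)** *For $i\le n$,*

$$\int_{G_i}S\le C\ell_i^2,\qquad\int_{G_i}a\le C\ell_i,\qquad\int_{G_i}|\dot\tau|\le C\ell_i^{9/4}.$$

**(c)** *In the inner region,*

$$M_n\int_{\Omega_n}S=o(E_n),\qquad M_n\int_{\Omega_n}a=o(1),\qquad\int_{\Omega_n}|\dot\tau|=o(v_n).$$

**(d)** *In the exterior, $h_{\rm ex}/2\le h\le2h_{\rm ex}$ and $\dot h^2\le h$.*

**(e)** *On $B_i$ with $i>n_0$, at time $s_i$, we have $h-z=o(d_i)$ and $\dot h-\dot z=o(d_i/\ell_i)$, where $z$ is the parabola (10).*

*Proof.* *Layers.* Apply Lemma 1 with $\ell=1$ and $A=\ell_i^{-5}$, starting from $s_{n_1}$ or from $t_*$. It bounds $h$, $\tau$ and $|\dot h|$ on the layers of $G_i$ by $\ell_i^{-C_0}$. We fix $Q$ so large that the integrals of $a,S,|\dot\tau|,h,\tau,\dot h^2$ over these layers are at most $\ell_i^3$.

*Launched walls.* Let $j=\lfloor i/4\rfloor<n$. Since $q\ge0$, the trajectory $h$ lies above the parabola (10) after $s_{j+1}$. So $h\ge c\ell_j^2$. Since $q\le\ell_j^4$ at those times, $|\ddot h|\le C$ and $|\dot h|\le C\ell_j$. The wall has length at most $\ell_i^3$, and $\ell_j\ge\ell_i^{1/4}$. This proves the bounds in (b) for all $i$ with $\lfloor i/4\rfloor<n$. On the wall of $G_{n_0-1}$ they are immediate, because $h\asymp1$ there.

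*Blocks.* Let $j=i-J_i$, so that $\ell_j=\Lambda_i\ell_i$. Lemma 1 with $\ell=\ell_i$ and $A=\varepsilon_i^{-6}$ gives the bounds in (a) from time $s_{j+1}$ on. For $i=n_0$, start at $t_*$ instead.

For $j<k<i$, comparison with (10) gives $h\ge c\ell_j\ell_k$ on $T_k$. Hence

$$
\int_{s_{j+1}}^{s_i}\frac q{h^2}\le C\sum_{j<k<i}\frac{I_k}{\ell_j^2\ell_k^2}\le C\varepsilon_i^2\Lambda_i\ell_i .
$$

This proves (e), and shows that $|\dot h|\le C\ell_j$ during the flight.

*The inner region.* Layers and launched walls contribute to (c) at most the sum over $i\ge n$ of the bounds in (b), which is negligible. What remains consists of the blocks $B_i$ with $i>n$ and the unlaunched walls, which lie in $[0,\ell_n^{12}]$. This set has measure at most $2\mu_n$. On it, (9) or the flight estimate gives $h\ge c\ell_n\rho_n$ and $|\dot h|/h\le C/\rho_n$. Its contributions to (c) are therefore bounded by constant multiples of

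$$
\frac{d_n^4}{\ell_n\rho_n^3}\le\Lambda_n^{-1/2}E_n,\qquad\frac{d_n^4}{(\ell_n\rho_n)^4}\le\Lambda_n^{-2},\qquad\frac{\mu_n}{\ell_n\rho_n^2}\le\Lambda_n^{-2}v_n .
$$

*The exterior.* The data on $B_{n_0}$, with (b) and (c) at $t_*$, give $|\lambda|\le C\ell_{n_0}^2$. Since $\ddot h\ge-2$ and $\ell_{n_0}^2=o(\kappa)$, we get $h\ge h_{\rm ex}/2$. Then $|\ddot h|\le4K$, so $|\dot h|\le C\ell_{n_0}$, and (d) follows. ∎

### The fixed point

For fixed $N$, the functions $h,1/h,\dot h,\ddot h$ are bounded independently of $p$. So the map $p\mapsto P[h,\dot h]$ takes values in a set of even functions on $[t_*,s_{N+1}]\times\mathbb R$ with a fixed sup bound and a fixed Lipschitz bound. This set is convex, and compact for locally uniform convergence.

The map is continuous. Indeed, if $p$ converges locally uniformly, then $(h,\dot h)$ converges pointwise and boundedly by Lemma 3, and we can pass to the limit in (3).

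The Schauder–Tychonoff theorem gives a fixed point. From now on,

$$
\ddot h=q/h^2-2,\qquad -p''+ap=S,\qquad p>0.
$$

## 5. The truncation is inactive

Write $p_i,h_i,\tau_i$ for the values at $m=m_i$. For $t\in T_n$ we add one more condition:

- **(P4)** $p_i\le\varepsilon_i^3\ell_i^4$ for $n_0-1\le i<n$.

**Proposition 5.** *If $K$ and then $n_0$ are large enough, independently of $N$, the fixed point satisfies (P1)–(P4) on $[t_*,s_{N+1}]$. In particular $q=p$ there, and $h$ solves (2)–(3).*

*Proof.* Let $\bar t\in T_n$ with $n>n_0$, and assume (P1)–(P4) for almost every $t\in[t_*,\bar t]$. This assumption is empty if $\bar t=t_*$. Then (4) holds up to $\bar t$. We prove stronger bounds at $\bar t$.

### Step 1. The pressure is almost constant on each block

The function $r=p'/p$ satisfies $r'+r^2\le a$. It follows that, for any $D>0$,

$$
|r(m)|\le\frac1D+\int_{m-D}^{m+D}a .
$$

Indeed, $\tilde r=r-\int_{m-D}^{\,\cdot}a$ satisfies $\tilde r'\le-\tilde r^2$ wherever it is positive, so $\tilde r(m)\le1/D$. The lower bound follows by reflection.

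Let $t\in T_k$ with $k>n_0$. Taking $D=m_i/2$, respectively $D=m_k$, and using Lemma 4, we get

$$
\frac{|p'|}p\le C_0\Big(\frac1{M_i}+\int_{B_i}a\Big)\le\ell_i^{-3-o(1)}\ \text{ on }B_i\ (i\le k),\qquad\frac{|p'|}p\le\ell_k^{-3-o(1)}\ \text{ on }[0,m_k]. \tag{14}
$$

In particular $p=(1+o(1))p_i$ on $B_i$ for $i\le k$. This step does not use (P1)–(P4).

### Step 2. Each block moves as a single column

Let $n_0\le i\le n$ and $m\in B_i$. The difference $\eta=h(\cdot,m)-h_i$ solves $\ddot\eta+\alpha\eta=f$, where

$$
\alpha=q(\cdot,m_i)\frac{h+h_i}{h^2h_i^2},\qquad f=\frac{q(\cdot,m)-q(\cdot,m_i)}{h^2}.
$$

The numerator of $f$ vanishes before $t_*$. On $T_k\cap[t_*,\bar t]$ it is at most $\mu_i\,\ell_{\min(k,i)}^{1-o(1)}$ in absolute value, by (14), (P1) and (P2).

Let $i>n_0$ and $j=i-J_i$. For $k\le j$, (9) gives

$$\ell_k^2\sup_{T_k}|f|\le\mu_i\ell_k^{-1-o(1)}\le\ell_i^{4-o(1)}.$$

Both trajectories are defined with the same landing time $b=t_i$. So Lemma 2 with $r=0$ gives $|\eta|+\ell_i|\dot\eta|\le\ell_i^{4-o(1)}$ at $s_{j+1}$. For $i=n_0$, we have $\eta=\dot\eta=0$ at $t_*$. In both cases (6) yields

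$$
|h-h_i|+\ell_i|\dot h-\dot h_i|\le\ell_i^{4-o(1)}\quad\text{on }B_i,\qquad\max(s_i,t_*)\le t\le\bar t .
$$

Together with Lemma 4(a), this gives at these times

$$
\begin{aligned}
M_i\int_{B_i}a&=(1+o(1))\,(d_i/h_i)^4,& M_i\int_{B_i}S&=d_i^4\,S(t,m_i)+O(\ell_i^5),\\
\int_{B_i}\dot\tau&=\mu_i\dot\tau_i+O(\ell_i^3),& M_i\int_{B_i}\ddot\tau&=d_i^4\,\ddot\tau_i+O(\ell_i^5).
\end{aligned} \tag{15}
$$

The last identity holds for almost every $t$, and also uses (4) and (14).

### Step 3. The impacts

Let $\phi_i$ equal $1$ on $[0,m_i]$, vanish beyond $m_{i-1}$, and be affine in between. Put $X_i=\int_0^\infty\phi_i\tau\,dm$. By (4),

$$
M_i\ddot X_i=p_i-p_{i-1}. \tag{16}
$$

On $B_{i-1}$ we have $\phi_i\le\ell_i^2$. By Lemma 4(a), that block therefore contributes to the integrals below no more than a gap does in Lemma 4(b).

Let $n_0<i\le n$ and $t\in T_i$ with $t\le\bar t$. In (16), insert (15) on $B_i$, and bound $|\ddot\tau|\le S+ap$ elsewhere using Lemma 4. With (P4) for $p_{i-1}$, this gives

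$$
d_i^4\ddot\tau_i=p_i+R,\qquad|R|\le o(E_i)+C\varepsilon_i^3\ell_i^4,\qquad\int|R|\,dt=o(I_i).
$$

Write $t=t_i+\theta_i\sigma$ and $h_i=d_iy(\sigma)$, and put $(\tilde p,\tilde R)=(p_i,R)\,\theta_i/I_i$. Then

$$
y_{\sigma\sigma}=\frac{\tilde p}{y^2}-\frac{2d_i}{W_i^2},\qquad(1/y)_{\sigma\sigma}=\tilde p+\tilde R .
$$

Let $\mathcal E=\big(y_\sigma^2+((1/y)_\sigma)^2\big)^{1/2}$. The pressure cancels in $\mathcal E\mathcal E_\sigma$, so

$$|\mathcal E_\sigma|\le2d_i/W_i^2+|\tilde R|.$$

The integral of the right side over $T_i$, in the variable $\sigma$, is $O(1/\Lambda_i)+o(1)$. At $t=s_i$, Lemma 4(e) and (10) give $y_\sigma=-1+o(1)$ and $1/y=o(1)$. Hence $\mathcal E=1+o(1)$ throughout, that is,

$$
y_\sigma\sqrt{1+y^{-4}}=-1+o(1). \tag{17}
$$

Next we locate the impact, with constants independent of $K$. For $\sigma<0$, the parabola (10) satisfies $z/d_i=(1+o(1))|\sigma|$, and $y\ge z/d_i$. By (P1),

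$$0\le(y-z/d_i)_{\sigma\sigma}\le4K\sigma^{-4}.$$

Integrating twice and using Lemma 4(e), we get $0\le y-z/d_i\le1$ for $\sigma\le-K$.

For $\sigma\ge-K$, integrate (17) from $-K$, and use

$$\Big|\int_1^y\sqrt{1+x^{-4}}\,dx-\Big(y-\frac1y\Big)\Big|\le1.$$

In both ranges we obtain $|y-1/y+\sigma|\le C_0+o(1)|\sigma|$. Therefore

$$
c_0\le\frac y{1+|\sigma|}\le C_0\quad(\sigma\le0),\qquad c_0\le(1+\sigma)\,y\le C_0\quad(\sigma\ge0). \tag{18}
$$

Finally, Lemma 4, (15) and (17) give

$$
\dot X_i=\mu_i\dot\tau_i+o(v_i)=v_i\big((1+y^4)^{-1/2}+o(1)\big). \tag{19}
$$

If $i<n$, it follows that at time $s_{i+1}$ we have $\dot X_i=(1+o(1))v_i$ and $h_i\asymp\xi_i$. The same holds for $i=n_0$, by the choice of the data on $B_{n_0}$.

### Step 4. The blocks after impact

Let $n_0\le i<n$ and $s_{i+1}\le t\le\bar t$. By (16) and (P4), $\dot X_i$ changes by at most $C\varepsilon_i^3\ell_i^2=o(v_i)$ during this time. So $\dot X_i=(1+o(1))v_i$.

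Applying this fact and (19) at level $i+1$, we get

$$-o(v_i)\le\dot X_{i+1}\le(1+o(1))v_{i+1},\qquad v_{i+1}\le v_i/4.$$

The function $\psi_i=\phi_i-\phi_{i+1}$ is nonnegative, is supported in $[m_{i+1},m_{i-1}]$, and equals $1+O(\ell_i^2)$ on $B_i$. Therefore

$$
\mu_i\dot\tau_i=\dot X_i-\dot X_{i+1}+o(v_i)\in[v_i/2,\,2v_i].
$$

Since $v_i\ell_i/\mu_i=1/\xi_i$, we conclude that

$$
h_i\asymp\xi_i,\qquad|\dot h_i|\le C\xi_i/\ell_i. \tag{20}
$$

### Step 5. The pressure at time $\bar t$

From here on we use only (3) and the bounds on its coefficients at $\bar t$. Define

$$
\Pi_i=\frac{M_i\int_{B_i}S}{1+M_i\int_{B_i}a}.
$$

For $i<n$, (15) and (20) give

$$
\Pi_i\asymp\xi_i^2=\varepsilon_i^4\Lambda_i^{-4}\ell_i^4,\qquad M_i\int_{B_i}a\ge c\,\varepsilon_i^{-4}. \tag{21}
$$

For $i=n$, (15) and (17) give

$$
\Pi_n=(2+o(1))\Big(\frac{I_n}{\theta_n}\,\frac{y^5}{(1+y^4)^2}+d_n^2\,\frac{y^2}{1+y^4}\Big).
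$$

Since $d_n^2\le I_n/\theta_n$, (18) implies

$$
c_0\xi_n^2\le\Pi_n\le C_0E_n,\qquad\text{and}\qquad\Pi_n\ge c_0E_n\ \text{ if }|\bar t-t_n|\le2\theta_n. \tag{22}
$$

*The exterior.* Lemma 4 gives $\int_0^2S\le C_0$. Since $p''\ge-S$ and $p'(0)=0$, we have $p'\ge-C_0$ on $[0,2]$. On $[1,\infty)$ we have $a\ge1/16$ and $S\le16$. Comparison there with $C_0\big(1+\exp(-(m-1)/4)\big)$ gives $p\le C_0$. Using $p''\ge-S$ and $p>0$ again, we obtain

$$
p\le C_0\ \text{ on }\mathbb R,\qquad|p'|\le C_0\ \text{ on }[0,1],\qquad\int_0^1ap\le C_0. \tag{23}
$$

By the integral bound, $p\le C_0\kappa^2$ at some point of the notch. By the Lipschitz bound, this holds on the whole notch. Thus $p\le C_0h_{\rm ex}^2$ in the exterior.

Moreover, for $m\in G_{n_0-1}$,

$$p'(m)\le \frac{p(\kappa)}{\kappa-m}+\int_m^\kappa S\le C\kappa.$$

Hence

$$
p_{n_0-1}\le p_{n_0}+C\ell_{n_0}^{9/2}. \tag{24}
$$

*Upper bounds on the blocks.* Test (3) against $\psi_i$ for $n_0\le i<n$, and against $\phi_n$. Discard the nonnegative term $ap$ outside the relevant block. Step 1, Lemma 4 and (21) give

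$$
p_i\le C\xi_i^2+C\varepsilon_i^4\big(p_{i-1}+p_{i+1}+\ell_i^5\big),\qquad p_n\le2\Pi_n+p_{n-1}+o(E_n). \tag{25}
$$

Let $Y=\max_{n_0-1\le i\le n}p_i/\ell_i^4$. By (24) and (25), we have $p_i\le C\varepsilon_i^4\ell_i^4(1+Y)$ for $i<n$. With (5) and (22), we also have $p_n\le o(1)\ell_n^4(1+Y)$. So $Y\le1$. Using (5) once more,

$$
p_i\le C\varepsilon_i^4\ell_i^4\quad(n_0-1\le i<n),\qquad p_n\le C_0E_n. \tag{26}
$$

*Lower bounds on the blocks.* Integrate (3) over $B_i$ and estimate the boundary terms by (14). This gives

$$
p_i\ge c_0\Pi_i\qquad(n_0\le i\le n). \tag{27}
$$

*Between the blocks.* Let $\mathcal J$ be an interval with $|\mathcal J|\int_{\mathcal J}a=o(1)$, and let $\mathcal L$ be the affine interpolation of the endpoint values of $p$. Then on $\mathcal J$,

$$
\mathcal L-o(1)\max\mathcal L\le p\le\mathcal L+|\mathcal J|\int_{\mathcal J}S .
$$

The upper bound follows from $-p''\le S$. The lower bound follows by comparison with the homogeneous equation, and it remains true if the endpoint values are replaced by smaller nonnegative numbers.

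Apply this to the gaps $G_i$ with $i<n$, and to $\Omega_n\cup(-\Omega_n)$. For the lower bounds, replace both endpoint values by their minimum. For the lower bound on $G_{n_0-1}$, use instead the interval $[m_{n_0},2m_{n_0-1}]$ with endpoint values $p_{n_0}$ and $0$. By Lemma 4, (21), (22), (26) and (27),

$$
c_0\Pi_n\le p\le C_0E_n\ \text{ on }[0,m_n],\qquad c\,\xi_i^2\le p\le o(\ell_i^4)\ \text{ on }\mathcal C_i\quad(i<n). \tag{28}
$$

### Step 6. Conclusion

The constants $c_0,C_0$ in (22), in (28) and in the exterior bound do not depend on $K$. Fix $K$ much larger than these $C_0$ and $c_0^{-2}$, and then take $n_0$ large. Note that $\varepsilon_i^5\ell_i^4=o(\xi_i^2)$.

Then every nonzero bound in (P1)–(P4) holds at $\bar t$ with a factor $2$ to spare. The bound $p\ge2E_n/K$ on $[0,m_n]$ holds whenever $|\bar t-t_n|\le2\theta_n$, which covers the jumps of $\underline q_n$.

Let $\bar t$ be maximal, and suppose $\bar t<s_{N+1}$. Choose $n$ with $\bar t\in[s_n,s_{n+1})$. Since $p$ is Lipschitz in $t$ uniformly in $m$, the conditions persist beyond $\bar t$. This is a contradiction. ∎

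From now on $K$ and $n_0$ are fixed, and constants may depend on them.

## 6. Smoothness of the data

**Proposition 6.** *The data $(h,\dot h)(t_*,\cdot)$ are smooth. For each $k$, their $C^k$ norm is bounded independently of $N$.*

*Proof.* Since $p''$ is bounded for fixed $N$, the map $m\mapsto q(\cdot,m)\in L^\infty$ is $C^1$. If it is $C^k$, then so is $(h,\dot h)$, by (13) and Lemma 3. Then it is $C^{k+2}$, by (3). So everything is smooth in $m$.

For the uniform bounds, fix $m\in\mathcal C_i$ with $i>n_0$, and let $j=\lfloor\nu(m)\rfloor$. Call a function of $t\in[s_{n_1},s_{j+2}]$ *tempered* if it is bounded by $C|t|^{-C}$ for some $C$ independent of $m$ and $N$. We start from three facts.

- The functions $q$ and $\partial_mq$ are tempered, by (23).
- The functions $h,1/h,\dot h$ and $\tilde z,1/\tilde z,\partial_t\tilde z$ are tempered, by (9) and by Lemma 1 on $T_{j+1}$.
- Each derivative of $(\nu,\beta)$ is bounded by a power of $1/\ell_j$. This follows from (12), because $i\le4j+3$.

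Suppose that the $m$-derivatives of $q$ of order at most $k$ are tempered, as are those of $h,\dot h,\tilde z,\partial_t\tilde z$ of order less than $k$.

The function $\eta=\partial_m^k\tilde z$ solves

$$\ddot\eta+2q\tilde z^{-3}\eta=f$$

with $f$ tempered, and $\eta(t_{n_1-1})=0$. The terminal condition is

$$
\tilde z(s)+(\tilde b-s)\,\partial_t\tilde z(s)-(\tilde b-s)^2=0,\qquad s=s_{j+2},\quad\tilde b=\beta\ell_{j+1}.
$$

Differentiating it $k$ times in $m$ bounds $\eta(\tilde b)$ by a power of $1/\ell_j$. Lemma 2, with $r$ large depending only on $k$, shows that $\eta$ and $\dot\eta$ are tempered.

The landing time is

$$L_j(\tilde z)=s_{j+1}+\tfrac12\Big(\partial_t\tilde z+\sqrt{(\partial_t\tilde z)^2+4\tilde z}\Big)(s_{j+1}),$$

and $\tilde z(s_{j+1})\asymp\ell_j^2$. So the derivatives of $b$ in (13) of order at most $k$ are bounded by a power of $1/\ell_j$.

The same application of Lemma 2, now to $z$, shows that $\partial_m^k(h,\dot h)$ is tempered up to $s_{j+1}$. By (6), this extends over the single remaining interval $T_{j+1}$. Finally, $p''=ap-S$ shows that the derivatives of $q$ of order at most $k+2$ are tempered. This closes the induction.

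If $t_*\le s_{j+2}$, evaluating at $t_*$ gives the required bound. Otherwise $i\le4n_0$, and the data near $m$ are determined by $\nu$, $\beta$ and the artificial past, so they do not depend on $N$. For $m>m_{n_0+1}$, the data depend on $N$ only through the bounded number $\lambda$. ∎

## 7. Proof of the Theorem

**Passing to the limit.** Let $h^N$ be the solution constructed above. Fix $n>n_0$. Up to time $s_n$ we have $\varepsilon_n^5\ell_n^4\le q\le1$ on $[0,m_{n_0-1}]$. So Lemmas 1 and 4(d) bound $h^N$, $1/h^N$ and $\dot h^N$ on $[t_*,s_n]\times\mathbb R$, uniformly for large $N$.

By Proposition 6, a subsequence of the data converges in every $C^k$. The limit is smooth and even, and has positive depth. It satisfies $h=1$ and $\dot h=u=0$ for $|m|\ge2$.

By Lipschitz dependence for the ordinary differential equation in $L^\infty$, the solutions converge uniformly on each $[t_*,s_n]\times\mathbb R$. The limit solves (2)–(3) on $[t_*,0)$. By Section 2 it keeps all its Sobolev regularity, and it gives a smooth solution of (1).

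**The singularity.** The label $m=0$ corresponds to $x=0$, and $\nu(0)=\lfloor N/4\rfloor\to\infty$. So (9) holds at $m=0$ on every $T_n$:

$$
c\,\varepsilon_n\ell_n^2\le h(t,0)\le C\ell_n^2\qquad(t\in T_n,\ n>n_0).
$$

On $T_n$ we have $|t|\asymp\ell_n$ and $1/\varepsilon_n\asymp\log\log(1/|t|)$. After translating and rescaling time, this is the stated estimate, with $T$ a fixed multiple of $|t_*|$. Since $u(t,0)=0$, the first equation of (1) gives

$$\int_0^tu_x(t',0)\,dt'=\log\frac{h_0(0)}{h(t,0)}\to+\infty.$$

**Small energy.** The energy is a fixed multiple of

$$\int\big(u^2+\dot h^2+4(h+\tau-2)\big)\,dm.$$

We evaluate it at $t_*$.

- By Lemma 4, $|u|\le C\ell_{n_0}^2$, and $u$ is supported in $|m|\le2$.
- The exterior contributes $O(\kappa)$ to the other terms.
- The interval $[0,m_{n_0-1}]$ has length $8\ell_{n_0}^3$. Off the layers, $h$ and $|\dot h|$ are at most $1$ there, and $\tau\le\ell_{n_0}^{-2-o(1)}$.
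- The layers contribute $O(\ell_{n_0}^3)$.

The constants here do not depend on $n_0$. So $\mathcal H$ and $T$ both tend to zero as $n_0\to\infty$. ∎
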